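# A short proof of the long time Boltzmann–Grad limit for short-range potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng, Jiang and Wu derived the Boltzmann equation from Newtonian particles with a short-range repulsive potential, for as long as the Boltzmann solution stays regular. Their theorem holds in every dimension $d\ge2$, with a power rate that is uniform over $|\log\varepsilon|$ particles. We give a short, self-contained proof based on backward collision trees. It needs no truncated dynamics, molecules, boxes or cutting algorithm, and it does not use their assumption of monotone scattering.

## 1. Introduction

Hilbert's sixth problem asks for a passage from the motion of atoms to the equations of fluids. Its first half is the kinetic limit: about $\varepsilon^{1-d}$ particles of size $\varepsilon$ should obey the Boltzmann equation as $\varepsilon\to0$.

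Lanford [Lan75] proved this for hard spheres and short times. King [Kin75] treated repulsive potentials using the reduced marginals of Grad [Gra58], and the short time theory was completed in [GST14, PSS14]. Pulvirenti and Simonella [PS17] showed that, for short times, the correlation error of $k$ hard spheres is $O(\varepsilon^{ck})$. Longer times were first reached near vacuum [IP89] and near equilibrium [BGS16].

Deng, Hani and Ma [DHM24] removed the time restriction for hard spheres, using a layered cumulant expansion that originates in [DH23]. Two works extend this to potentials. Deng, Jiang and Wu [DJW26] enlarge the molecules and cutting algorithms of [DHM24] and obtain a quantitative theorem in all dimensions. OpenAI [OAI26] avoids molecules and allows attractive potentials, in dimension three, for a fixed number of particles and without a rate.

This paper gives a short proof of the full theorem of [DJW26].

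### 1.1. Setup and the main result

Write $\mu=\varepsilon^{1-d}$ and $z_i=(x_i,v_i)\in\mathbb R^{2d}$.

**Definition 1.1 (The dynamics).** The particles obey
$$\dot x_i=v_i,\qquad \dot v_i=-\varepsilon^{-1}\sum_{j\ne i}\nabla\Phi\big((x_i-x_j)/\varepsilon\big).$$
As in [GST14, DJW26], we use the standard fact that the flow $\mathcal H(t)$ of finitely many particles is defined almost everywhere, preserves Lebesgue measure, and conserves
$$H=\sum_i|v_i|^2+U,\qquad U=\sum_{i\neq j}\Phi\big((x_i-x_j)/\varepsilon\big).$$
Put $S(t)F=F\circ\mathcal H(-t)$.

**Definition 1.2 (The grand canonical ensemble).** Let $f_0$ be a probability density. On configurations of $\mathcal N$ particles, the initial law has density proportional to
$$\frac{\mu^{\mathcal N}}{\mathcal N!}\,f_0^{\otimes\mathcal N}\prod_{i<j}\mathbf 1_{|x_i-x_j|\ge\varepsilon}.$$
We write $\mathbf P,\mathbf E$ for this law. The correlation functions are defined by
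$$\int\phi\,f_n(t)=\mu^{-n}\,\mathbf E\sum_{|Y|=n}\phi(z_Y(t)),$$
where $Y$ runs over ordered tuples of distinct particles.

**Definition 1.3 (The Boltzmann equation).** This is the equation
$$(\partial_t+v\cdot\nabla_x)f=Q(f,f)=\iint\big((v-v_*)\cdot\nu\big)_+(f'f_*'-ff_*)\,d\nu\,dv_*,\qquad f(0)=f_0,\tag{1.1}$$
understood along characteristics. Here $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$, where $\omega$ is the apsidal direction of the two-body orbit with data $(v-v_*,\nu)$.

**Assumption 1.4.** The potential $\Phi$ is radial, nonnegative and supported in the unit ball. On $0<r<1$ it is $C^2$ with $\Phi'<0$. It is unbounded at $0$, and vanishes at $r=1$ with bounded derivatives. For some $c>0$ and $C_\Phi^0\ge0$,
$$|\Phi'(r)|\ge c(1-r)^{C_\Phi^0}\qquad(1/2\le r<1).$$

**Theorem 1.5.** *Let $d\ge2$, $\beta>0$ and $\alpha\ge1$, and let $\Phi$ satisfy Assumption 1.4. Suppose that (1.1) has a solution on $[0,T]$ with $|f|\le Ae^{-2\beta|v|^2}$, and that*
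$$\sum_{j\in\mathbb Z^d}\ \sup_{|x-j|\le\sqrt d,\ v}e^{2\beta|v|^2}\big(f_0+|\nabla_xf_0|\big)\le B_0.\tag{1.2}$$
*If $\varepsilon$ is small depending on $(d,T,\beta,A,B_0,\Phi,\alpha)$, then for all $t\in[0,T]$ and $n\le|\log\varepsilon|^\alpha$,*
$$\|f_n(t)-f(t)^{\otimes n}\|_{L^1}\le\varepsilon^\theta,\qquad \theta=\frac1{300\,d\,(C_\Phi^0+4)}.$$

**Remark 1.6.** Assumption 1.4 follows from Assumptions 1.5 and 1.7 of [DJW26], with $C^0_\Phi=0$ when $\Phi'(1^-)<0$. So the case $\alpha=1$ contains their main theorem. Their further condition $r\Phi''+2\Phi'\ge0$ is not needed.

**Remark 1.7 (OpenAI's work).** In method, the closest earlier work is [OAI26]. The following ideas used below appear there and are not claimed as new:

- cancellation against detached copies;
- a single energy budget for all layers;
- a preliminary bound on close groups by integration at a fixed time;
- the occupancy formula for the initial cumulants;
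- hiding a branch until its first contact, and using the isotropy of its scattering parameters.

The proof outlined in [OAI26, §1.2] expands on a fine time mesh, by inclusion–exclusion over generations of interaction components. It has to handle groups whose position is not yet fixed and to select subtrees of bounded size, and its integration trees differ from its cancellation families. None of these steps occurs here. On the other hand, we use repulsivity in an essential way and do not recover the attractive potentials of [OAI26].

### 1.2. Ideas of the proof

1. **One hierarchy.** We smooth the indicator in Grad's reduced marginals. The product rule then gives an exact hierarchy without boundary traces. Its iterates are backward trees in which every new line hangs from an existing one. As in [DHM24], we subtract the Boltzmann solution at $L$ intermediate times and continue only the remaining, *marked*, lines.

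2. **Large trees have many marked lines.** By Cauchy–Schwarz, a set of trees with $N$ lines weighs at most $C^N$ times the square root of a probability. Trees with few marked lines are summable when $L$ is large. Below each marked line there must be a recollision or an explicit small factor.

3. **Many recollisions are unlikely.** In a block of $\eta N$ consecutive attachments, most parents are distinct and older than the block. The subtrees below these attachments are disjoint. We integrate them in the reverse order of their first recollisions and gain a power of $\varepsilon$ from half of them. This replaces the cutting algorithm.

4. **Multi-particle collisions are not analyzed.** We only need few lines to be close to another line at any given time. This follows from Liouville's theorem and the convexity of the sum of mutual distances. Convexity replaces the collision bound of [BFK98] and the boxes of [DJW26].

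5. **Continuity in time replaces the truncated dynamics.** We stop trees that grow too fast, as in [BGS16]. A weak bound on $f_n$ makes the stopped trees negligible. The expansion then yields a strong bound, which implies the weak bound for a fixed additional time.

### 1.3. Parameters and notations

Constants $C$ depend on $(d,T,\beta,A,B_0,\Phi)$ but not on the number $L$ of layers. Constants $C^*,c^*$ may also depend on $L$. The letter $\Lambda$ denotes a power of $|\log\varepsilon|$, which may change from line to line and may depend on every fixed parameter. We choose $\varepsilon$ last. Put
$$\zeta=\varepsilon^{1/(10d)},\qquad \kappa=\zeta^{1/(C_\Phi^0+4)},\qquad \delta=\varepsilon\zeta^{-4},\qquad R=\varepsilon\zeta^{-5},\qquad n_0=\lceil|\log\varepsilon|^{\alpha+2}\rceil.$$
Then $\mu R^d=\varepsilon^{1/2}$ and $\varepsilon^\theta=\kappa^{1/30}$.

Let $\rho(x)=\sum_jc_je^{-|x-j|}$, where the $c_j$ are the terms of (1.2) normalized to have sum one. Then $0<\rho\le1$, $|\nabla\rho|\le\rho$ and $\int\rho\le C$. By Lemma A.1,
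$$|f(t,x,v)|+\frac{|f(t,x+y,v)-f(t,x,v)|}{|y|}\le C\rho(x)e^{-\beta|v|^2}\qquad(0<|y|\le1).\tag{1.3}$$
Our weights are $M_n^\gamma=e^{-\gamma H}\prod_{i\le n}\rho(x_i)$.

Definition 1.2 gives $f_n(0)\le f_0^{\otimes n}$. Hence
$$\int f_n(t)\le1,\qquad \mathbf E\Big(\sum_i\big(1+|v_i(0)|^2\big)\Big)^p\le(Cp^2\mu)^p.\tag{1.4}$$

## 2. Collision trees and the cumulant formula

### 2.1. The hierarchy

Let $\chi(r)=\min(1,(r-1)_+)$ and $\chi_{ij}=\chi(|x_i-x_j|/\varepsilon)$. For a tuple $Y$ put $\iota_Y=\prod_{i\in Y,\,j\notin Y}\chi_{ij}$. Define the reduced correlation functions $0\le F_n\le f_n$ by
$$\int\phi\,F_n(t)=\mu^{-n}\,\mathbf E\sum_{|Y|=n}\iota_Y(t)\,\phi(z_Y(t)).$$

For a finite set $G$ of particles, join each pair independently with probability $1-\chi_{ij}$, and let $\pi(G)$ be the probability that the resulting graph is connected. Let $\Omega_m$ be the set of $(y_1,\dots,y_m)$ with $1<|y_1|<2$ that are connected by links of length at most $2$. By Cayley's formula, $C^{-m}\le|\Omega_m|\le C^m(m-1)!$.

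For $G=\{n+1,\dots,n+m\}$ define
$$\mathcal C_mF(z)=\frac{\varepsilon^{m-1}}{(m-1)!}\sum_{p\le n}\int_{\Omega_m\times\mathbb R^{dm}}\dot r\,\vartheta\,\pi(G)\,F(z,z_G)\,dy\,dv_G,\tag{2.1}$$
where
$$x_{n+i}=x_p+\varepsilon y_i,\qquad \dot r=(v_{n+1}-v_p)\cdot\frac{y_1}{|y_1|},\qquad \vartheta=\prod_{\substack{i\le n,\ j\in G\\(i,j)\ne(p,n+1)}}\chi_{ij}.$$

**Lemma 2.1.** *For every measurable integer-valued function $\bar m(u)\ge1$,*
$$F_n(t)=S(t-s)F_n(s)+\int_s^tS(t-u)\Big[\sum_{m<\bar m(u)}\mathcal C_mF_{n+m}(u)+\mathcal R(u)\Big]du.\tag{2.2}$$
*The remainder $|\mathcal R|$ is bounded by (2.1) with $m=\bar m$ and with $|\dot r|$, $1$, $f_{n+\bar m}$ in place of $\dot r$, $\pi(G)$, $F$.*

*Proof.* Let $\phi$ be bounded. The function $\psi(u)=\phi(\mathcal H(t-u)z_Y(u))$ is locally constant where $\iota_Y>0$, since no outside force then acts on $Y$. So $\iota_Y\psi$ is Lipschitz, with derivative
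$$\psi\sum_{p\in Y,\ a\notin Y}\dot\chi_{pa}\prod_{\substack{i\in Y,\ j\notin Y\\(i,j)\ne(p,a)}}\chi_{ij}.$$
In the random graph on the complement of $Y$, the component of $a$ equals $G$ with probability $\pi(G)\prod_{i\in G,\,j\notin Y\cup G}\chi_{ij}$. Insert the sum of these probabilities, which is one. The factors involving particles outside $Y\cup G$ combine into $\iota_{Y\cup G}$.

Now sum over $Y$ and take expectations, which (1.4) justifies. Since $\mu^m\varepsilon^{dm-1}=\varepsilon^{m-1}$, the terms with $|G|=m<\bar m$ give $\mathcal C_mF_{n+m}$.

The component can have $\bar m$ or more vertices only if $a$ lies in a set of exactly $\bar m$ particles outside $Y$ that is connected at range $2\varepsilon$. Summing over such sets bounds $\mathcal R$. ∎

### 2.2. Cumulants

For sets of labels $Y\subset X$ put $\Gamma_{X,Y}=e^{-\beta(U(z_X)-U(z_Y))}\le1$. We define $E_X$ by either of the equivalent relations
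$$E_X=\sum_{Y\subset X}\Gamma_{X,Y}\,(-f)^{\otimes(X\setminus Y)}F_Y,\tag{2.3}$$
$$F_X=\sum_{Y\subset X}\Gamma_{X,Y}\,f^{\otimes(X\setminus Y)}E_Y,\tag{2.4}$$
with $E_\varnothing=F_\varnothing=1$. These are the correlation errors of [PS17], with a factor $\Gamma$ that keeps track of potential energy.

**Lemma 2.2.** *If $j$ of the points $x_1,\dots,x_n$ are at distance more than $4\varepsilon$ from all the others, then $|E_n(0)|\le C^n\varepsilon^jM_n^\beta$.*

*Proof.* Let $\iota_i$ be the product of $\chi(|x_i-x|/\varepsilon)$ over all positions $x$ of the random initial configuration. By Definition 1.2, $F_Y(0)=f_0^{\otimes Y}\,\mathbf E\prod_{i\in Y}\iota_i$ if the points of $Y$ are $\varepsilon$-separated, and $F_Y(0)=0$ otherwise.

In (2.3), each of the $j$ isolated points therefore produces a factor $\iota_i-1$ inside the expectation. Their product vanishes unless $j$ disjoint balls of radius $2\varepsilon$ are all occupied. This has probability at most $(C\mu\varepsilon^d)^j$. ∎

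### 2.3. Trees

Fix $t\le T$ and $1\le k\le|\log\varepsilon|^\alpha$. The *grid times* $\tau_\ell=\ell t/L$ divide $[0,t]$ into $L$ *layers*. On the layer $[\tau_{\ell-1},\tau_\ell]$, let $g_n$ be the Duhamel series that solves
$$g_n(s)=S(s-\tau_{\ell-1})\big[e^{-\beta U}f(\tau_{\ell-1})^{\otimes n}\big]+\int_{\tau_{\ell-1}}^sS(s-u)\,\mathcal C_1g_{n+1}(u)\,du.\tag{2.5}$$
It converges by Proposition 3.1. The notation $g_1(\tau_\ell)$ always refers to this layer.

**Definition 2.3 (The expansion).** Start from $E_k(t)$. Its $k$ particles are the *roots*, and they are *marked* at $\tau_L$. If $X$ is the marked set at $\tau_\ell$ with $\ell\ge1$, do the following.

1. Apply (2.3) with $-f=(g_1-f)-g_1$. Each marked particle either stays in the *main class* $Y$, which carries $F_Y$, or starts its own class, a *copy*, which carries $-g_1$, or ends as a *source* with factor $g_1-f$.
2. Expand the product of the classes down to $\tau_{\ell-1}$, by iterating (2.2) and (2.5) with the Leibniz rule.
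3. At $\tau_{\ell-1}$ the copies end with the data in (2.5). Apply (2.4) to the main class. The particles in the cumulant are marked at $\tau_{\ell-1}$, and the others end with factor $f$.

The particles marked at time $0$ end with the factor $E_X(0)$.

Each term is an integral over *trees*, read backward in time. The trajectory of a particle in a tree is a *line*, defined on a closed time interval. Each class moves by its own Newtonian flow.

At times $t>t_1>\dots>t_J$ there are *attachments*. Attachment $e$ adds a group $G_e$ of $m_e$ new lines, with the next free labels, to the class of a *parent* $p_e$, as in (2.1). The first line $a_e$ of the group is its *leader* and the others are *followers*. We write $N$ for the total number of lines. The integrand is
$$\pm\,\Psi\prod_e\frac{\varepsilon^{m_e-1}}{(m_e-1)!}\,\dot r_e\,\vartheta_e\,\pi(G_e),\tag{2.6}$$
where $\Psi$ is the product of all end factors and all factors $\Gamma$.

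Let $n(s)=n_0e^{\lambda(t-s)}$, with a constant $\lambda$ to be chosen. We *stop* at the first attachment after which the number of lines created so far exceeds $n(t_e)$. In the main class this is done by the choice of $\bar m$ in (2.2). A stopped tree thus has exactly $\lfloor n(t_J)\rfloor+1$ lines. Its classes end at $t_J$, with factors bounded by $f_n(t_J)$ for the main class and by $|g_n(t_J)|$ for a copy. Trees that are not stopped are *complete*. The expansion is finite, and $N\le\Lambda$ throughout.

### 2.4. The cumulant formula

The *family* of a line marked at $\tau_\ell$, $\ell\ge1$, consists of this line and its descendants within the layer $[\tau_{\ell-1},\tau_\ell]$. The line is *neutral* at $\tau_\ell$ if it is not a source and its family

- contains no follower created in this layer,
- contains no line marked at $\tau_{\ell-1}$, and
- stays at distance more than $4\varepsilon$ from all other lines.

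**Proposition 2.4.** *We have $E_k(t)=\mathrm{Main}_k+\mathrm{Err}_k$. Here $\mathrm{Main}_k$ is the contribution of the complete trees without neutral lines, and $\mathrm{Err}_k$ is that of the stopped trees.*

*Proof.* In a complete tree with a neutral line, take the first pair $(\ell,i)$ such that $i$ is neutral at $\tau_\ell$. Move its family from the main class to a copy, or back. No trajectory changes, so the set of neutral pairs does not change.

All factors $\chi$ between the family and other lines equal one, and $U$ has no cross terms. In both versions the family ends with $e^{-\beta U}$ times a product of factors $f$. Only the sign of (2.6) changes, so these trees cancel in pairs. ∎

## 3. Statements of the estimates

The theorem follows from four propositions. The number $L$ is a large constant, fixed in Sections 6 and 7.

**Proposition 3.1.** *We have $|g_n|\le C^nM_n^{\beta/2}$ and $|g_1(\tau_\ell)-f(\tau_\ell)|\le\kappa^{1/3}M_1^{\beta/2}$.*

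**Proposition 3.2.** *There is $C^*$, independent of $\lambda$ and $\alpha$, such that for $k\le K\le|\log\varepsilon|^\alpha$,*
$$\|\mathrm{Main}_k\|_{L^1}\le\kappa^{k/27},\qquad \big\|\big(|\mathrm{Main}_k|-(C^*)^KM_k^{\beta/4}\big)_+\big\|_{L^1}\le\varepsilon^{12dK}.$$

Consider the *strong bound* and the *weak bound*
$$\big\|\big(F_n(s)-C_0^KM_n^{\beta/4}\big)_+\big\|_{L^1}\le\varepsilon^{10dK},\tag{S}$$
$$\big\|\big(f_n(s)-C_1^KM_n^{\beta/8}\big)_+\big\|_{L^1}\le\varepsilon^{8dK}.\tag{W}$$
We say that such a bound *holds up to time $t$* if, for every $\alpha$ and all $\varepsilon$ small depending on $\alpha$, it holds for $s\le t$ and $n\le K\le|\log\varepsilon|^\alpha$.

**Proposition 3.3.** *If* (W) *holds up to time $t$, and $\lambda$ is large depending on $C_1$ and $L$, then $\|\mathrm{Err}_k\|_{L^1}\le2^{-n_0}$.*

**Proposition 3.4.** *For every $C_0\ge1$ there are $C_1$ and $\tau>0$ with the following property. If* (S) *holds up to a time $t\in\tau\mathbb N_0$, then* (W) *holds up to time $\min(t+\tau,T)$.*

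*Proof of Theorem 1.5 assuming Propositions 3.1–3.4.* Suppose (W) holds up to some time, with any constant $C_1$. Insert Propositions 3.2 and 3.3 into (2.4) and use (1.3). This gives (S) up to the same time with $C_0=CC^*$, which does not depend on $C_1$.

Fix this $C_0$, large enough that (S) holds at time $0$, and take $C_1,\tau$ from Proposition 3.4. After finitely many steps both bounds hold up to time $T$. Therefore
$$\|E_k(t)\|_{L^1}\le2\kappa^{k/27}\qquad(t\le T,\ 1\le k\le|\log\varepsilon|^\alpha).$$

Since $F_1=f+E_1\ge0$, letting $\varepsilon\to0$ gives $f\ge0$. Conservation of mass then gives $\|f(t)\|_{L^1}=1$. By (2.4),
$$\|F_n-f^{\otimes n}\|_{L^1}\le Cn^2\varepsilon^d+2\big((1+\kappa^{1/27})^n-1\big)\le\tfrac12\varepsilon^\theta.$$
Finally, $F_n\le f_n$ and (1.4) give $\|f_n-F_n\|_{L^1}\le1-\int F_n\le\frac12\varepsilon^\theta$. ∎

## 4. Preparations: reduction to probabilities

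A line is *small* if it is a follower, or a source, or is marked at time $0$ and lies there at distance more than $4\varepsilon$ from the other marked lines.

The *type* $\sigma$ of a tree records $N$, the group sizes, and the number of grid times at which each line is marked. For each marked line it also records the choice made in step 1 at its last marking, or whether it is isolated if that marking is at time $0$. Let $N_*$ be the number of lines marked at least once, and $q$ the number of small lines.

There are at most $2^N$ choices of group sizes, $2^N$ choices of marked lines, and $3L+3$ choices for each marked line. So there are at most $(12L+12)^N$ types with $N$ lines, and
$$\sum_{\sigma\text{ with }N\text{ lines}}Z_\sigma^{-1}\le2^{-N},\qquad Z_\sigma:=8^N(3L+3)^{N_*}.\tag{4.1}$$

Given a type and root states $z$, draw the following independently:

- the times, as $J$ uniform points of $[0,T]$ put in decreasing order;
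- each parent, uniformly in $\{1,\dots,N\}$;
- each $y_e$, uniformly in $\Omega_{m_e}$;
- each new velocity, with density proportional to $e^{-\gamma_0|v|^2}$, where $\gamma_0=\beta/64$.

Call this law $\mathbb P_z$. Write $\mathbb P$ when the roots are also drawn independently, with density proportional to $\rho(x)e^{-\gamma_0|v|^2}$. An outcome is *valid* if it defines a tree of the given type with every $\vartheta_e\ne0$. Events concerning the whole tree are always intersected with validity.

The *total energy*
$$\mathscr E=H(z)+\sum_eH(z_{G_e})$$
does not depend on the times or the parents. Read backward, the sum of the energies of the classes increases by $H(z_{G_e})$ at each attachment. It decreases when lines end or classes split, and these losses add up to $\mathscr E$. In particular, the lines present at any time satisfy $\sum|v_i|^2\le\mathscr E$.

Each loss appears in the exponent of an end factor or of a factor $\Gamma$. So if every end factor in $n$ variables is bounded by $C^nM_n^\gamma$, with $\gamma\le\beta$, then
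$$|\Psi|\le C^Ne^{-\gamma\mathscr E}\prod_i\rho(x_i^{\rm end}).\tag{4.2}$$

For an event $\mathcal A$ put
$$W_z(\mathcal A)=\mathbb E_z\Big[e^{-2\gamma_0\mathscr E}\,\mathbf 1_{\mathcal A}\prod_e|\dot r_e|\Big],$$
and define $W(\mathcal A)$ in the same way using $\mathbb P$.

**Lemma 4.1.** *Suppose (4.2) holds with $\gamma\ge\beta/8$. The trees of one type that lie in $\mathcal A$ contribute at most*
$$C^N\varepsilon^{N-k-J}M_k^{\gamma/2}(z)\,W_z(\mathcal A)\tag{4.3}$$
*in absolute value. The $L^1$ norm of this is at most $C^N\varepsilon^{N-k-J}W(\mathcal A)$. Moreover,*
$$W_z(\mathcal A)\le C^N\,\mathbb E_z\big[e^{-2\gamma_0\mathscr E}\mathbf 1_{\mathcal A}\big]^{1/2},\tag{4.4}$$
*and likewise for $W$.*

*Proof.* The displacements of the roots add up to at most $T\sqrt{k\mathscr E}\le\gamma_0\mathscr E+CN$. Since $\log\rho$ is $1$-Lipschitz and $\gamma/2\ge4\gamma_0$,
$$|\Psi|\le C^NM_k^{\gamma/2}(z)\,e^{-3\gamma_0\mathscr E}.$$
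One factor $e^{-\gamma_0\mathscr E}$ pays for the Gaussian densities. Normalizing the times and parents costs $(NT)^J/J!\le C^N$. Normalizing $y_e$ costs $|\Omega_{m_e}|/(m_e-1)!\le C^{m_e}$. This proves (4.3), and the $L^1$ bound follows by integration.

For (4.4), average $\prod_e\dot r_e^2$ over $p_J,p_{J-1},\dots$ in turn. The average over $p_e$ is at most $2|v_{a_e}|^2+2\mathscr E/N$. These bounds have sum at most $4\mathscr E$, so their product is at most $(4\mathscr E/J)^J\le C^Ne^{2\gamma_0\mathscr E}$. Now apply Cauchy–Schwarz. ∎

Put $V=\sqrt N|\log\varepsilon|$. By (4.4),
$$W_z(\mathscr E>V^2)\le\varepsilon^N.\tag{4.5}$$

## 5. Recollision estimates

In this section the type is fixed and $N\le\Lambda$.

### 5.1. Branches

Let $\bar t_e$ be the point of $t-\delta\mathbb Z$ such that $t_e$ lies in the *cell* $(\bar t_e-\delta,\bar t_e]$. The *skeleton* is the list of all $\bar t_e$ and $p_e$. An attachment is *crowded* if $\bar t_e$ is within $\zeta$ of a grid time or of some $\bar t_{e'}$ with $e'\ne e$. Given the skeleton, the variables $(t_e,y_e,v_{G_e})$ of an uncrowded attachment are independent of all the others, and $t_e$ is uniform in its cell.

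For $m>0$ we have
$$\mathbb P_z(\text{at least }m\text{ attachments are crowded})\le(\Lambda\zeta)^{m/2}.\tag{5.1}$$
Indeed, two-color a spanning forest of the closeness graph on the attachment times and grid times. One color contains $\lceil m/2\rceil$ attachment times that each lie within $2\zeta$ of a point of the other color. A union bound gives (5.1).

For an attachment with $m_e=1$, let $w=v_{a_e}-v_{p_e}$ at time $t_e$, and let $b=|y_e\wedge w|/|w|$ be the impact parameter. The attachment is *deflecting* if $y_e\cdot w>0$ and $b<1$. Otherwise the two lines, left alone, do not interact in the past. It is *degenerate* if $|w|<\kappa$ or $b\in[0,\kappa]\cup[1-\kappa,1]$.

**Definition 5.1.**

1. Two lines have an *encounter* at time $s$ if they are within $4\varepsilon$, or if they are within $R$ and $s$ is one of the $\bar t_e$. The pair $\{a_e,p_e\}$ is exempt during $(t_e-\delta,t_e]$.
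2. The *branch* of a root consists of the root and all its descendants. The branch of an attachment $e$ consists of $G_e$, of the part of $p_e$ below $\bar t_e$ if $e$ is deflecting, and of everything that descends from these. We call the root, or $e$, the *seed* of the branch.
3. A branch is *plain* if its attachments, including the seed, are uncrowded and have no followers. It *fails* if one of its lines has an encounter.
4. An attachment $e$ is *clean* if at time $\bar t_e$ no other line is within $R$ of $p_e$.

### 5.2. One branch

Fix the skeleton and a plain branch. If the seed is an attachment, prescribe its *kind*, deflecting or not. Let the branch evolve alone among *obstacles*. These are at most $N$ given curves of speed at most $V$, each beginning at time $t$ or in the cell of an attachment outside the branch. We allow three situations:

- The seed is an attachment $e$. The state of $p_e$ at $\bar t_e$ is given, has speed at most $V$, and is farther than $R$ from every obstacle other than the line $p_e$ itself.
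- The seed is a random root.
- The seed is a fixed root of speed at most $V$, and there are no obstacles.

**Lemma 5.2.** *The following event has probability at most $\Lambda\kappa$: the seed is of the prescribed kind, all velocities drawn for the branch have modulus at most $V$, and the branch has a degenerate attachment or an encounter with itself or with an obstacle.*

*Proof.* All speeds are at most $\Lambda$. We add the attachments in order and discard an event of probability $\Lambda\kappa$ at each step. We maintain the following property: with the remaining attachments omitted, the branch has no encounter, and its lines are straight outside the intervals $[t_e-\delta,t_e]$.

A random root has bounded density in position. Its straight line therefore has an encounter with probability at most $\Lambda(\varepsilon^{d-1}+R^d)$.

Consider the next attachment $e$. The parent is straight and $R$-isolated at $\bar t_e$. Since $\Lambda\delta\ll R$ and $e$ is uncrowded, no third line comes near the pair during $[t_e-\delta,\bar t_e]$. Work in the frame where the parent rests at the origin above $t_e$.

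The law of $(y_e,w)$ is dominated by $\Lambda$ times the uniform law on $\Omega_1\times\{|w|\le\Lambda\}$. We use the latter law, which is rotation invariant. Degenerate data have probability at most $C\kappa$.

Put $r_0=\varepsilon/\zeta$. For nondegenerate data, Lemma A.2 shows that the leader, and also the parent if $e$ is deflecting, stays within $r_0$ of a ray $s\mapsto(s-t_e)\xi$ with $|\xi|\ge\zeta$. Given $|\xi|$, the direction of $\xi$ is uniform and independent of $t_e$. In the deflecting case the two rays separate at speed $|w|\ge\kappa$. The two lines then have no encounter with each other, because $\kappa\delta\gg r_0$ and $\kappa\zeta\gg R$.

Fix a time $s$ and a ball $B$ of radius $h$. The condition $(s-t_e)\xi\in B$ confines $t_e$ to an interval of length $2h/\zeta$, and confines the direction of $\xi$ to a cap. If $t_e-s\ge\delta$, then $t_e-s\ge(\bar t_e-s)/2$. Hence
$$\Pr\big(t_e-s\ge\delta,\ (s-t_e)\xi\in B\big)\le\min\Big(1,\frac{2h}{\zeta\delta}\Big)\,\frac{Ch}{\zeta(\bar t_e-s)}.\tag{5.2}$$

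Compare each ray with the obstacles and with the existing lines of the branch, omitting the old parent line if $e$ is deflecting. These curves do not depend on the variables of $e$. An approach within $4\varepsilon$ is detected on a time mesh of step $r_0/\Lambda$ with $h=Cr_0$. Summing (5.2) over this mesh gives
$$\frac{\Lambda r_0}{\zeta^2\delta}\log\frac T\delta\le\Lambda\zeta.$$
An approach within $R$ at a time $\bar t_{e'}\le\bar t_e-\zeta$ has probability at most $\Lambda R/\zeta^2\le\Lambda\zeta$, by (5.2) with $h=2R$. This completes the step. ∎

### 5.3. Many branches

Call a set of attachments *separated* if their parents are distinct and were all created before the first of these attachments. Their branches are then disjoint, and no branch contains the parent of another seed.

**Lemma 5.3.** *For $m>0$, each of the following events, intersected with $\{\mathscr E\le V^2\}$, has probability at most $(\Lambda\kappa)^{m/2}$.*

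1. *Under $\mathbb P$: at least $m$ roots have plain branches that fail.*
2. *Under $\mathbb P_z$: there is a separated set of at least $m$ clean attachments whose branches are plain and fail.*

*Proof.* Fix the skeleton. For each failing branch take its first encounter in backward time, and a partner line in that encounter. Order the branches by decreasing encounter time. Break ties either by increasing or by decreasing index.

If a partner belongs to another of these branches, that branch has an encounter at the same time. So for one of the two orders, at least half of the branches have a partner outside all later branches. Keep $m'=\lceil m/2\rceil$ of them, say $B_1,\dots,B_{m'}$, with encounter times $s_1\ge\dots\ge s_{m'}$. There are at most $(2N)^{m'}$ choices for this list and the kinds of its seeds. Fix one.

Let $\mathcal T_j$ be the tree computed with $B_j,\dots,B_{m'}$ deleted. We follow it only while it is valid and has speeds at most $V$. It does not depend on the variables of the deleted branches.

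On $[s_j,t]$ no force acts between a deleted branch and any line outside that branch. Indeed, these branches have no encounter above $s_j$. The only exempt pairs that leave them belong to non-deflecting seeds, and such a pair moves freely during its exemption because the seed is clean and uncrowded. So on $[s_j,t]$ the true tree consists of $\mathcal T_j$ together with the deleted branches evolving alone.

The partner of $B_j$ lies in $B_j$ or in $\mathcal T_j$. Hence the event $\mathcal A_j$ of Lemma 5.2 occurs for $B_j$, with the lines of $\mathcal T_j$ as obstacles. We include the hypotheses of that lemma in $\mathcal A_j$.

The event $\mathcal A_j$ does not depend on the variables of $B_{j+1},\dots,B_{m'}$. Integrate the variables of $B_{m'},B_{m'-1},\dots,B_1$ in this order. Each integration gives a factor $\Lambda\kappa$. ∎

### 5.4. Few lines are close together

Fix $\eta>0$. Let $\mathcal K$ be the event that $\mathscr E\le V^2$ and, at some time $u\in[0,t]\cap(t-\delta\mathbb Z)$, at least $\eta N$ lines are within $R$ of another line.

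**Lemma 5.4.** *If $k\le\eta N/4$, then $W(\mathcal K)^2\le\Lambda^N\varepsilon^{\eta N/8-q-1}$.*

*Proof.* We have $W(\mathcal K)^2\le\mathbb E[\mathbf 1_{\mathcal K}\prod_e\dot r_e^2]$. Fix $u$, the parents, the number of attachments above $u$, and the layer of each. There are at most $\Lambda^N/\varepsilon$ choices. Integrate out the attachments below $u$ at a cost $\Lambda^N$. Let $n$ be the number of remaining lines, and let $\mathcal K_u$ be the corresponding event for them at time $u$.

*Step 1: states at time $u$.* Extend each line to $[u,t]$ by free flight outside its lifetime. For fixed attachment times this is a piecewise Hamiltonian flow. So the map from the states of the roots and groups to the state $\mathbf z\in\mathbb R^{2dn}$ at time $u$ preserves Lebesgue measure.

Put $r_e(s)=|x_{a_e}(s)-x_{p_e}(s)|$ and
$$\varphi_e(s)=\varepsilon^{-1}\dot r_e(s)^2\,\mathbf 1_{r_e(s)<2\varepsilon},\qquad \rho^*(x)=\sup_{|y|\le VT}\rho(x+y).$$
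Then $\int\rho^*\le\Lambda$. Since $dy_e=\mu^{m_e}\varepsilon^{-m_e}dx_{G_e}$ and there are at most $q$ followers, the expectation is at most
$$\Lambda^N\varepsilon^{-q}\mu^{n-k}\int\mathbf 1_{\mathcal K_u}\prod_{i\le k}\rho^*(x_i(u))\prod_e\varphi_e(t_e)\,dt_e\;d\mathbf z.\tag{5.3}$$

*Step 2: clocks.* Read the tree forward from $u$. Lines start to interact at prescribed grid times, and $G_e$ is switched off at $t_e$. For fixed $\mathbf z$, the motion up to $t_e$ depends only on the smaller attachment times. So we may substitute
$$c_e=\int_u^{t_e}\varphi_e(s)\,ds,\qquad dc_e=\varphi_e(t_e)\,dt_e,$$
starting with the largest time. By Lemma A.3, $c_e\le\Lambda$.

Fix the numbers $c_e>0$ and the velocities at time $u$. These range over a set of volume $\Lambda^N$. The motion now obeys the following rule: when $\int_u^s\varphi_e$ first reaches $c_e$, switch off the lines of $G_e$ that are connected to $a_e$ at range $2\varepsilon$. This rule is local in the sense of Lemma A.4, because the clock runs only while $a_e$ is within $2\varepsilon$ of $p_e$.

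*Step 3: positions.* Take the roots as anchors in Lemma A.4, with $R'=R$. The attachments join every line to a root. The graph at time $u$ has rank $r\ge\eta N/2-k\ge\eta N/4$. So $\mu^{n-k}$ times the volume of the other positions is at most
$$\Lambda^N(\mu R^d)^{\eta N/4}=\Lambda^N\varepsilon^{\eta N/8}.$$
Integrating the root positions against $\rho^*$ in (5.3) finishes the proof. ∎

## 6. Proof of Proposition 3.1

The terms of the series (2.5) are trees in one layer, without followers, that satisfy (4.2) with $\gamma=\beta$. All $J$ times fall in the layer with probability at most $L^{-J}$. By Lemma 4.1, the $J$-th term is at most $C^{n+J}L^{-J/2}M_n^{\beta/2}$. We take $L$ so large that $CL^{-1/10}\le1/3$ for the constants of this section. This proves the first assertion.

For a pair with data $(y,v,v_*)$, let $v^-,v_*^-$ be its velocities in the distant past. We claim that
$$Q(f,f)(v)=\int_{\Omega_1\times\mathbb R^d}\dot r\,f(v^-)f(v_*^-)\,dy\,dv_*.\tag{6.1}$$
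To see this, integrate $\dot r$ along a line parallel to $w$ with impact parameter $b$. The outgoing and incoming halves give $\pm|w|(2-\max(1,b))_+$. For $b\ge1$ they cancel. For $b<1$ they give the gain and loss terms of (1.1), since $|w|$ times the area on the impact disk equals $(w\cdot\nu)_+d\nu$.

Iterating Duhamel's formula with (6.1) expands $f(\tau_\ell)$ over the same parameters as $g_1(\tau_\ell)$. In these Boltzmann trees, the new line starts at the position of its parent, the velocities jump at once, and there is no other interaction. Lemma 4.1 applies to them with $U=0$. It also shows that the remainder tends to zero. In both series, the terms with $J>|\log\varepsilon|$ add up to at most $C\varepsilon M_1^{\beta/2}$.

Let $J\le|\log\varepsilon|$. The part with $\mathscr E>V^2$ is negligible by (4.5). By (5.1) and Lemma 5.2, the particle tree has a crowded attachment, a degenerate attachment or an encounter with probability at most $\Lambda\kappa$. In either series these parameters contribute at most
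$$C^{J+1}\min(L^{-J},\Lambda\kappa)^{1/2}M_1^{\beta/2}\le3^{-J}\Lambda\kappa^{2/5}M_1^{\beta/2}.$$

For the other parameters, the two trees have the same $\dot r_e$ and the same end velocities. All $\vartheta_e$ equal one, and $U=0$ at $\tau_{\ell-1}$. By Lemma A.2, the end positions differ by at most $CN\varepsilon/\kappa$. By (1.3) and Lemma 4.1, the two contributions differ by at most $3^{-J}\Lambda(\varepsilon/\kappa)M_1^{\beta/2}$. Summing over $J$ proves the second assertion. ∎

## 7. Proof of Proposition 3.2

Let $\mathcal S$ be the event that the tree is complete and has no neutral line. Let $I_\sigma$ be the contribution of type $\sigma$ to $\mathrm{Main}_k$. By (4.3), Lemma 2.2 and Proposition 3.1, each small line brings a factor at most $\kappa^{1/3}$. So
$$|I_\sigma(z)|\le C^N\kappa^{q/3}\,W_z(\mathcal S)\,M_k^{\beta/4}(z).\tag{7.1}$$

**Lemma 7.1.** *On $\mathcal S$, consider a plain branch without small lines. If its seed is a root, or an attachment whose leader is marked at some time, then the branch fails.*

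*Proof.* Among that root or leader and its descendants, take a line marked at $\tau_\ell$ with $\ell$ minimal. If $\ell=0$, it is within $4\varepsilon$ of another line at time $0$, because it is not small. If $\ell\ge1$, it satisfies every condition for neutrality except possibly the last. So its family comes within $4\varepsilon$ of a line outside the family.

This pair is not exempt. An exempt pair would come from an attachment of the branch. That attachment is uncrowded, so its exemption lies in the interior of one layer, where the leader and the parent belong to the same family. ∎

**Part 1: a gain for each root.** We claim that for every type,
$$\kappa^{q/3}W(\mathcal S)\le C^N\kappa^{k/13}.\tag{7.2}$$
This is clear if $q\ge k/3$. Otherwise, by Lemma 7.1, either at least $k/3$ attachments are crowded, or at least $k/3$ roots have plain branches that fail. On $\{\mathscr E\le V^2\}$ this has probability at most $(\Lambda\kappa)^{k/6}$, by (5.1) and Lemma 5.3. Now use (4.4) and (4.5).

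**Part 2: large trees.** Let $D$ be a constant independent of $L$. We choose $L$ and $\eta$ so that, whenever $N\ge100k/\eta$,
$$\kappa^{q/3}W_z(\mathcal S\setminus\mathcal K)\le D^{-N}Z_\sigma^{-2},\qquad \kappa^{q/3}W(\mathcal K)\le\varepsilon^{c^*N}.\tag{7.3}$$
We will have $\eta\le1/100$. If $q\ge\eta^2N$, both bounds follow from the factor $\kappa^{q/3}$. So assume $q<\eta^2N$. The second bound then follows from Lemma 5.4. For the first there are two cases, separated by a threshold $\eta_0\le1$.

*Case 1: $N_*\le\eta_0N$.* Fix the number $j_\ell$ of attachments in each layer. There are at most $2^{J+L}$ choices. They determine the number $n_\ell$ of lines present in each layer, and $\sum_\ell n_\ell\le N+LN_*$. Each parent must be one of these lines. So the probability of a valid outcome with these $j_\ell$ is at most
$$\frac{J!}{L^J}\prod_{\ell=1}^L\frac{(n_\ell/N)^{j_\ell}}{j_\ell!}\le L^{-J}e^{N+LN_*}.$$
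Since $q\ge N-k-J$, $\kappa^{1/3}\le L^{-1/2}$ and $N_*\ge1$, (4.4) gives
$$\kappa^{q/3}W_z(\mathcal S)\le C^NL^{-N/4}e^{LN_*}.$$
Choose $L$ with $L^{1/4}\ge128\,CD$, and then $\eta_0$ with $(e^L(3L+3)^2)^{\eta_0}\le2$. This gives (7.3).

*Case 2: $N_*>\eta_0N$.* By (4.5) we may assume $\mathscr E\le V^2$. Call an attachment $e$ *special* if $p_e$ is within $R$ of another line at time $\bar t_e$, or if $p_e$ was created by, or was the parent of, one of the previous $\lfloor\eta N\rfloor$ attachments.

The set of lines that would make $e$ special does not depend on $p_e,p_{e+1},\dots$. Outside $\mathcal K$ it has at most $3\eta N+q\le4\eta N$ elements. Revealing the parents in order, we get
$$\mathbb P_z\big(\mathscr E\le V^2,\ \mathcal K^c,\ \text{at least }\eta_0N/2\text{ special attachments}\big)\le2^N(4\eta)^{\eta_0N/2}.$$
Choose $\eta\le\eta_0/100$ so small that, by (4.4), this event contributes at most $\frac12D^{-N}Z_\sigma^{-2}$.

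On the remaining event, at least
$$N_*-k-q-\eta_0N/2\ge\eta_0N/4$$
attachments are not special and have a marked leader. Divide all attachments into at most $2/\eta$ blocks of at most $\lfloor\eta N\rfloor$ consecutive ones. Some block contains at least $\eta\eta_0N/8\ge3\eta^2N$ of these attachments. They are clean and separated.

Fewer than $\eta^2N$ of their branches contain a small line. By Lemma 7.1, either at least $\eta^2N$ attachments are crowded, or at least $\eta^2N$ of these branches are plain and fail. By (5.1) and Lemma 5.3, this has probability at most $2(\Lambda\kappa)^{\eta^2N/2}$. For small $\varepsilon$ this proves (7.3).

**Part 3: summation.** By (7.1) and (7.2), the types with $N<100k/\eta$ contribute at most $(C^*)^k\kappa^{k/13}$ in $L^1$. For larger $N$, take the geometric mean of (7.2) and (7.3). If $D$ is large compared with the constants in (7.1) and (7.2), which do not depend on $L$, this gives
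$$\|I_\sigma\|_{L^1}\le\kappa^{k/26}Z_\sigma^{-1}.$$
Summing with (4.1) proves the first assertion.

For the second, fix a large constant $C_*\ge100/\eta$. The types with $N\le C_*K$ contribute at most $(C^*)^KM_k^{\beta/4}$ pointwise, by (7.1) and (4.4). For $N>C_*K$, the parts outside $\mathcal K$ add up to at most $M_k^{\beta/4}$, by (7.3) and (4.1). The parts in $\mathcal K$ have total $L^1$ norm at most
$$\sum_{N>C_*K}(CL)^N\varepsilon^{c^*N}\le\varepsilon^{12dK}.$$
The parameters $\lambda$ and $\alpha$ entered only through $\Lambda$, so they affect only how small $\varepsilon$ must be. ∎

## 8. Proof of the error term estimates

*Proof of Proposition 3.3.* A stopped tree has $N=\lfloor n(t_J)\rfloor+1$ lines, so $n_0<N\le|\log\varepsilon|^{\alpha+3}$. Apply (W) with $K=N$ to its main class:
$$f_n(t_J)\le C_1^NM_n^{\beta/8}+h,\qquad 0\le h\le f_n(t_J),\qquad \|h\|_{L^1}\le\varepsilon^{8dN}.$$

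For the first term, (4.2) holds with $\gamma=\beta/8$ and an extra factor $C_1^N$. By the stopping rule, at most $\max(k,e^{-2}N)\le N/4$ lines are created above time $t_J+2/\lambda$. So either there are at least $N/4$ followers, or at least $N/2$ attachment times lie in an interval of length $2/\lambda$. The latter has probability at most $2^NN(2/(\lambda T))^{N/2-1}$. By Lemma 4.1, the types with $N$ lines contribute in $L^1$ at most
$$(CLC_1)^N\big(\varepsilon^{N/4}+\lambda^{-N/5}\big)\le4^{-N},$$
if $\lambda$ is large.

For the term $h$, fix the type, the parents and the times, and use the end states of all lines as variables. As in Step 1 of Lemma 5.4, this preserves Lebesgue measure. Passing from $y$ to $x$ costs at most $\varepsilon^{-dN}$, and $|\dot r_e|\le2\sqrt{\mathscr E}$. The other end factors are integrable, and together with the factors $\Gamma$ they decay exponentially in their share of $\mathscr E$. So the total is at most
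$$\Lambda^N\varepsilon^{-dN}\int(1+H)^{N/2}h\le\Lambda^N\varepsilon^{-dN}\,\|h\|_{L^1}^{1/2}\Big(\int(1+H)^Nf_n\Big)^{1/2}.$$
The energy of a tuple is at most that of the whole gas. So by (1.4) the last integral is at most $(\Lambda\mu)^{2N}$, and the total is at most $\varepsilon^N$. Summing over $N>n_0$ proves the proposition. ∎

The same change of variables, with $f_n$ in place of $h$, shows that all integrals in Definition 2.3 converge absolutely.

*Proof of Proposition 3.4.* Take $\tau=1/(4CC_0)$, with $C\ge1$ the constant in (A.1) for $\gamma=\beta/4$. Consider the windows $[i\tau,(i+1)\tau]$ with $i\tau\le t$. In each window, join two particles of the gas if they come within $2\varepsilon$, and call the components *clusters*. Let $\mathcal B$ be the event that some cluster has more than $n_0$ particles.

Let the clusters grow with time, and consider the first moment at which one exceeds $n_0$. This moment is $0$ with probability at most $\mu(C\varepsilon)^{n_0}$, by Cayley's formula and $f_n(0)\le f_0^{\otimes n}$. Otherwise it lies in some $(i\tau,(i+1)\tau]$, and clusters of size at most $n_0$ merge at that moment.

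Some connected union $Y$ of these clusters has size $n\in(n_0,2n_0]$. It satisfies $\iota_Y(i\tau)=1$, and it is connected under its own flow. By (S) with $K=n$ and by (A.1) with one anchor,
$$\mathbf P(\mathcal B)\le\mu(C\varepsilon)^{n_0}+C\Big(\frac T\tau+1\Big)\sum_{n=n_0+1}^{2n_0}\Big(\mu(CC_0)^n\tau^{n-1}+\mu^n\varepsilon^{10dn}\Big)\le2^{-n_0}.$$

Now let $s\in[i\tau,(i+1)\tau]$ and $n\le K\le|\log\varepsilon|^\alpha$. By (1.4) and Cauchy–Schwarz, $\mathcal B$ contributes at most $\Lambda^n2^{-n_0/2}\le\varepsilon^{10dK}$ to $f_n(s)$ in $L^1$.

Outside $\mathcal B$, take the union of the clusters on $[i\tau,s]$ that meet a given $n$-tuple. It has at most $nn_0$ particles, has $\iota=1$ at time $i\tau$, and moves by its own flow. So the rest of $f_n(s,z)$ is at most
$$\sum_{j\le nn_0}\frac{\mu^j}{j!}\int\mathbf 1_{\rm conn}\,F_{n+j}\big(i\tau,\mathcal H(i\tau-s)(z,z')\big)\,dz',$$
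where $\mathbf 1_{\rm conn}$ requires each of the $j$ extra particles to be joined to the tuple.

Apply (S) with $K+j$ in place of $K$. By (A.1), the pointwise parts add up to at most $2(CC_0)^KM_n^{\beta/8}$. The other parts have $L^1$ norm at most $\sum_j\mu^j\varepsilon^{10d(K+j)}\le2\varepsilon^{10dK}$. This proves (W) with $C_1=2CC_0$. ∎

## Appendix A. Some auxiliary results

The first lemma is a variant of [DHM24, Proposition A.1].

**Lemma A.1.** *The estimate (1.3) holds.*

*Proof.* Let $h$ be $f$ or the difference quotient $(f(x+y)-f(x))/|y|$. It solves a linear equation whose coefficients are bounded by $Ae^{-2\beta|v|^2}$. For $\epsilon'>0$ put
$$m=(\rho(x)+\epsilon')\exp\big(C't-\beta(2-t/T)|v|^2\big),\qquad X=\sup_{t\le T}\|h/m\|_\infty<\infty.$$
Conservation of energy in a collision gives $|(\partial_t+v\cdot\nabla_x)h|\le C(1+|v|)Xm$. For large $C'$,
$$(\partial_t+v\cdot\nabla_x)m\ge\big(C'+\beta|v|^2/T-|v|\big)m\ge2C(1+|v|)m.$$
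Integrating along characteristics gives $X\le\|h(0)/m(0)\|_\infty+X/2$. The first term is at most $C$ by (1.2). Let $\epsilon'\to0$. ∎

**Lemma A.2.** *Consider an isolated pair with nondegenerate data and $|w|\le\Lambda$, in the frame of the parent at the attachment. In backward time, any interaction is over after time $C\varepsilon/\kappa^2$. Each particle stays within $C\varepsilon/\kappa$ of the ray issued from the parent's position with that particle's asymptotic velocity. This velocity has modulus at least $\zeta$ for the leader, and also for the parent if the pair is deflecting.*

*Proof.* Only the deflecting case needs proof. Rescale to $\varepsilon=1$. The relative position $y$ solves $\ddot y=-2\nabla\Phi(y)$ and has angular momentum $b|w|$. Half of the angle swept by the full orbit is
$$\Theta=\int_{r_*}^\infty\frac{b\,dr}{r^2\sqrt{1-b^2/r^2-4\Phi(r)/|w|^2}},$$
where $r_*$ is the least distance. Since $\Phi$ decreases, the radicand is at least $b^2(r_*^{-2}-r^{-2})$, so $\Theta\le\pi/2$. The part $r\ge1$ contributes $\arcsin b$.

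Inside the unit ball the angular speed is at least $b|w|$, so the interaction lasts at most $\pi/(b|w|)$. It begins within time $2/|w|$, and both speeds are at most $|w|$. This proves the first two claims. The asymptotic speed of the leader is $|w|\sin\Theta\ge b|w|\ge\kappa^2$.

Inside the ball, $y$ makes an angle at most $\arccos b$ with the apsidal direction. So the parent acquires speed at least $bI$, where $I=\int|\Phi'(|y|)|\,ds$. Put $h=\min(1-b,1/4)\ge\kappa$. The undeflected straight line passes through a point at radius $1-h$.

Suppose $I\le h|w|/16$. Then for a time $2/|w|$ after entering the ball, the orbit stays within $h/4$ of that line. It therefore spends time at least $h/(2|w|)$ within $h/2$ of that point. Assumption 1.4 gives $I\ge ch^{C_\Phi^0+1}/|w|$. In both cases $bI\ge\kappa^{C_\Phi^0+4}=\zeta$. ∎

The next lemma rests on a classical convexity property of repulsive systems; compare [Vas79, Ill89].

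**Lemma A.3.** *Let $n$ particles of speed at most $V$ satisfy*
$$\dot v_i=\sum_j\phi_{ij}(s)\,\nu_{ij},\qquad \phi_{ij}=\phi_{ji}\ge0,\qquad \nu_{ij}=\frac{x_i-x_j}{|x_i-x_j|}.$$
*Then each distance $r_{ij}=|x_i-x_j|$ satisfies $\int\dot r_{ij}^2\,\mathbf 1_{r_{ij}<2\varepsilon}\,ds\le C\varepsilon n^2V$.*

*Proof.* We have $\ddot r_{il}\ge\nu_{il}\cdot(\dot v_i-\dot v_l)$ in the sense of distributions. With $\nu_{ii}=0$, this gives
$$\sum_{i<l}\ddot r_{il}\ge\sum_{i<j}\phi_{ij}\sum_l\nu_{ij}\cdot(\nu_{il}-\nu_{jl})\ge2\sum_{i<j}\phi_{ij}\ge\sum_i|\dot v_i|.$$
Indeed, each term of the inner sum is nonnegative by convexity of $x\mapsto|x-x_l|$, and the terms $l=i,j$ equal one. Hence $\sum_i\int|\dot v_i|\le2n^2V$.

For $r=r_{ij}$,
$$\frac d{ds}\big(\dot r\,\min(r,2\varepsilon)\big)\ge\dot r^2\,\mathbf 1_{r<2\varepsilon}-2\varepsilon\big(|\dot v_i|+|\dot v_j|\big).$$
Integrating proves the lemma. ∎

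The last lemma is the usual estimate for dynamical clusters; compare [BGSS22]. Suppose that $n$ trajectories on $[0,\tau]$ are determined by their initial positions. A *contact* is an approach within $2\varepsilon$. Call the rule *local* if, until a subset first has a contact with its complement, its motion depends only on its own initial positions and commutes with their common translation.

**Lemma A.4.** *For a local rule, fix the initial positions of $k\ge1$ anchors and a radius $R'\ge2\varepsilon$. Consider the other initial positions for which*

- *$\sum_i|\dot x_i|\le nV$ at all times,*
- *a chain of contacts joins every trajectory to an anchor, and*
- *the graph of initial distances at most $R'$, with the anchors identified, has rank $r$ (the number of edges of a spanning forest).*

*They form a set of volume at most*
$$\frac{(Cn^2R'^{\,d})^r}{r!}\cdot\frac{(Cn^2V\tau\varepsilon^{d-1})^{n-k-r}}{(n-k-r)!}.$$

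*Consequently, consider the forward or backward Newtonian flow over a time at most $\tau\in[\varepsilon,1]$, with $k$ anchors $z$ and $j=n-k$ other particles $z'$. For each time $s$ of that interval,*
$$\frac{\mu^j}{j!}\int\mathbf 1_{\rm conn}\,M_n^\gamma\big(\mathcal H(s)(z,z')\big)\,dz'\le C^n\tau^jM_k^{\gamma/2}(z),\tag{A.1}$$
*where $\mathbf 1_{\rm conn}$ is the second condition above and $C$ depends on $\gamma$.*

*Proof.* There are at most $n^{2r}/r!$ choices of spanning forest, and each edge vector lies in a ball of volume $CR'^{\,d}$. One free translation remains for each component without anchors.

These components then merge, one pair at a time, at $n-k-r$ ordered times. Until two components merge, their motions do not depend on their relative translation. That translation is determined by the pair $(i,l)$ in contact, the time and the direction of the contact. The Jacobian is at most $C\varepsilon^{d-1}|\dot x_i-\dot x_l|$, and the relative speeds add up to at most $2n^2V$. Integrate the mergers from last to first. The ordered times produce the second factorial.

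For (A.1), fix the velocities $v'$ and restrict to $h-1<H\le h$, where $h\ge H(z)+|v'|^2$ is an integer. Use the first part with $R'=2\varepsilon$ and $V=\sqrt{h/n}$, and sum over $r$. Since $n^j/j!\le e^n$, the volume multiplied by $\mu^j/j!$ is at most $C^n\tau^j(1+V)^j\le C^n\tau^je^{\sqrt{nh}}$.

Moving the factors $\rho$ of the anchors back to their initial positions costs another $e^{\sqrt{nh}}$. Finally $e^{2\sqrt{nh}}\le C^ne^{\gamma h/4}$. Sum over $h$ and integrate over $v'$. ∎
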